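\documentclass[11pt]{amsart}
\usepackage{amssymb,amsthm,amsmath}
\usepackage{fullpage}
\usepackage{enumitem}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\m}{\mathfrak{m}}
\newcommand{\n}{\mathfrak{n}}
\newcommand{\p}{\mathfrak{p}}
\newcommand{\bF}{\mathbb{F}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cT}{\mathcal{T}}\newcommand{\ol}{\overline}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Div}{div}

\title{$F$-injectivity does not deform for terminal singularities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Over every algebraically closed field of positive characteristic we construct a $\bQ$-factorial terminal singularity which is not $F$-injective, although it contains an $F$-injective, $\bQ$-factorial, terminal Cartier divisor. The discrepancies over the singular loci can be made arbitrarily large. In contrast, $F$-injectivity deforms whenever the canonical divisor is Cartier. In characteristic two it already fails for a quotient of a smooth variety by the Klein four-group, of Gorenstein index two.
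\end{abstract}
\maketitle

\section{Introduction}

Let $(R,\m)$ be a Noetherian local ring and $f\in\m$ a nonzerodivisor. A class of singularities \emph{deforms} if $R$ belongs to it whenever $R/fR$ does. Some classes deform unconditionally, for example Du Bois singularities \cite{KS16}. Others need a hypothesis on the canonical divisor. Thus $F$-purity and $F$-regularity do not deform in general \cite{Fed83,Sin99}, but they do in the $\bQ$-Gorenstein setting \cite{AKM98,PS23}.

A local ring of characteristic $p>0$ is \emph{$F$-injective} if Frobenius acts injectively on each module $H^i_\m(R)$. The deformation problem for this class goes back to Fedder \cite{Fed83}. If $R/fR$ is $F$-injective, then so is $R$ in each of the following cases:
\begin{enumerate}[label=(\roman*)]
\item $R$ is Cohen--Macaulay \cite{Fed83};
\item $R/fR$ is $F$-split \cite[Corollary 4.13]{HMS14}, or merely $F$-full \cite[Corollary 3.8]{MQ18};
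\item every $H^i_\m(R)$ has an $F$-stable secondary representation \cite[Theorem 3.4]{DSM22}.
\end{enumerate}
Schwede and Simpson \cite{SS26} recently showed that the answer is negative in general. Their ring is a four-dimensional domain of characteristic two. It is not normal, and its residue field is imperfect.

One may ask whether a hypothesis on the canonical divisor restores deformation, as it does for $F$-purity. Besides requiring $K_R$ to be $\bQ$-Cartier, one can require $R$ and $R/fR$ to be log canonical, log terminal, or even $\bQ$-factorial and terminal. The last is the most restrictive of the standard classes of the minimal model program. We prove that none of these hypotheses suffices, in any positive characteristic.

\begin{theorem}[Propositions \ref{prop.terminal} and \ref{prop.special}, Theorem \ref{thm.failure}]\label{thm.main}
Let $k$ be an algebraically closed field of characteristic $p>0$, and let $\lambda\ge0$. There exist a local ring $(R,\m)$ of a closed point on a $k$-variety and a nonzero element $s\in\m$ such that:
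\begin{enumerate}[label=(\alph*)]
\item $R$ and $R/sR$ are normal, $\bQ$-factorial and terminal. For both rings, every divisor centered in the singular locus has discrepancy greater than $\lambda$.
\item $R/sR$ is $F$-injective.
\item $R$ is not $F$-injective.
\end{enumerate}
The ring $R$ is the ring of invariants of a finite abelian group acting on a factorial $F$-pure complete intersection.
\end{theorem}

Here ``$\bQ$-factorial'' cannot be improved to ``factorial''. This follows quickly from the methods of \cite{HMS14}, and may be known to experts.

\begin{theorem}[Section \ref{sec.corollaries}]\label{thm.qG}
Let $(R,\m)$ be an $F$-finite local ring with $\omega_R\cong R$, for example a factorial one. If $f\in\m$ is a nonzerodivisor and $R/fR$ is $F$-injective, then $R$ and $R/fR$ are $F$-pure.
\end{theorem}

In characteristic two, the complete intersection can be taken regular, and the index can be taken as small as Theorem \ref{thm.qG} allows.

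\begin{theorem}[Section \ref{sec.klein}]\label{thm.klein}
If $p=2$, the ring $R$ of Theorem \ref{thm.main} can be chosen to be the ring of invariants of $\bZ/2\times\bZ/2$ acting on a regular local ring, with $2K_R$ Cartier.
\end{theorem}

Our examples have large dimension. We do not determine the least dimension of a terminal counterexample, and we do not know whether a quotient of a regular ring, or a terminal ring of index two, can be a counterexample for odd $p$.

The source of the failure is borrowed from \cite{SS26}. It is the automorphism $\beta\mapsto\beta+s^2$, which becomes trivial modulo $s$ and so creates $s$-torsion in cohomology. In \cite{SS26} this torsion is placed in the cohomology of a projective family, and the ring is a cone over that family. We place it in the cohomology of a finite group instead. The relation between group cohomology and the depth of invariant rings is classical \cite{ES80,Fog81}, and wild quotients were used by Totaro and Yasuda to produce terminal singularities that are not Cohen--Macaulay \cite{Tot19,Yas19}.

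The construction has two steps. First we build a small reducible ring $Z$ with an action of $(\bZ/p)^2$ whose cohomology has the required Frobenius structure. The $s$-torsion must avoid $H^1$, so that taking invariants commutes with reduction modulo $s$, and no Frobenius-nilpotent class may survive modulo $s$. Next we perturb the equations of a complete intersection covering $Z$, using many new variables on which the action is weakly ramified. This leaves the higher group cohomology unchanged, while the discrepancies grow with the number of variables.

The same rings show that $F$-injectivity is not $\m$-adically stable for terminal singularities, and that a terminal $F$-injective ring need not be $F$-full. See Section \ref{sec.corollaries}.

\section{Preliminaries}

Throughout, $k$ is algebraically closed of characteristic $p>0$, and $F$ is the absolute Frobenius. We use freely that $F$-injectivity localizes \cite[Proposition 3.3]{DM24}.

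\subsection{Local cohomology of rings of invariants}

Let $G=\langle\sigma\rangle$ have order $p$, and put $\tr=1+\sigma+\dots+\sigma^{p-1}$. For a $k[G]$-module $L$, the complex
\[
\cK(G,L)=\big[\,L\xrightarrow{\ \sigma-1\ }L\xrightarrow{\ \tr\ }L\xrightarrow{\ \sigma-1\ }\cdots\big],
\]
placed in degrees $\ge0$, computes $H^*(G,L)$. For a product $G\times H$ of two such groups, $\cK(G\times H,L)$ denotes the total complex of $\cK(G,\cK(H,L))$. For a group $P$ of either kind, set
\[
\cT(P,L)=\cK(P,L)/L^P .
\]
Its cohomology is $H^j(P,L)$ in degree $j\ge1$ and is zero otherwise.

Free $k[P]$-modules are both projective and injective, and have no higher cohomology. If two terms of a short exact sequence are free, so is the third. The tensor product over $k$ of a free module with any module is free. An injection with free cokernel, or a surjection with free kernel, induces a quasi-isomorphism on $\cT(P,-)$.

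If $P$ acts on a $k$-algebra $A$, then $\cK(P,A)$ and $\cT(P,A)$ are complexes of $A^P$-modules on which $F$ acts termwise. Their local cohomology, computed by tensoring with a \v Cech complex, therefore has a Frobenius action.

\begin{lemma}[cf.\ \cite{ES80,Fog81}]\label{lem.invariants}
Let $P$ act on a finitely generated Cohen--Macaulay $k$-algebra $A$. Let $\n$ be a $P$-stable prime of height $d$, put $\m=\n\cap A^P$, and localize at $\m$. Write $\cK=\cK(P,A)$ and $\cT=\cT(P,A)$. The following hold compatibly with Frobenius.
\begin{enumerate}[label=(\alph*)]
\item $H^i_\m(A^P)\cong H^{i-1}_\m(\cT)$ for $i<d$.
\item There is an exact sequence $0\to H^{d-1}_\m(\cT)\to H^d_\m(A^P)\to H^d_\m(A)$.
\item $H^i_\m(\cK)$ is zero for $i<d$, is $H^d_\m(A)^P$ for $i=d$, and is $H^i_\m(\cT)$ for $i>d$.
\end{enumerate}
\end{lemma}

\begin{proof}
The only prime over $\m$ is $\n$, so $A$ has local cohomology only in degree $d$. Hence $H^i_\m(\cK)=H^{i-d}(P,H^d_\m(A))$. Now use the long exact sequence of $0\to A^P\to\cK\to\cT\to0$ and the vanishing of $H^i_\m(A^P)$ for $i>d$.
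\end{proof}

If each $H^j(P,A)$ with $j\ge1$ has local cohomology only in degree one, then the other hypercohomology spectral sequence gives
\begin{equation}\label{eq.dimone}
H^{j+1}_\m(\cT)\cong H^1_\m(H^j(\cT))\qquad\text{for all }j,
\end{equation}
again compatibly with Frobenius.

\subsection{A weakly ramified action}

For a power $q$ of $p$, let the additive group $\bF_q$ act on
\[
O_q=k[v,(1-v^{q-1})^{-1}]\qquad\text{by}\qquad c\cdot v=\frac{v}{1+cv}.
\]
The next lemma is a special case of a general property of weakly ramified covers \cite{Koc04}.

\begin{lemma}\label{lem.weak}
The ideal $vO_q$ is a free module over the group algebra of $\bF_q$. So is the ideal generated by the variables in any tensor power of $O_q$, with the diagonal action.
\end{lemma}

\begin{proof}
In the coordinate $w=1/v$ the action is $w\mapsto w+c$. The ideal $vO_q$ consists of the rational functions that vanish at $w=\infty$ and have poles only in $\bF_q$. Filtering by pole order shows that the functions $(w^q-w)^{-j}(w+c)^{-1}$, for $j\ge0$ and $c\in\bF_q$, form a basis. This basis is permuted freely. The second assertion follows from $O_q=k\oplus vO_q$.
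\end{proof}

From now on $q=p^2$. In $O_q^{\otimes(q-1)}$, with variables $v_1,\dots,v_{q-1}$, define the invariant $\psi$ and its derivative $g$ by
\[
\psi=\sum_{c\in\bF_q}\ \prod_{i=1}^{q-1}\frac{v_i}{1+cv_i},\qquad g=\frac{\partial\psi}{\partial v_1}.
\]
The sum $\sum_c c^j$ is $0$ for $0\le j<q-1$ and is $-1$ for $j=q-1$. So the expansion of $\psi$ at the origin is
\begin{equation}\label{eq.psi}
\psi=-v_1\cdots v_{q-1}\sum_{|\alpha|=q-1}v^\alpha+(\text{terms of higher degree}).
\end{equation}
In particular, $(v_1\cdots v_{q-1})^2$ occurs in $\psi$. A monomial of lowest degree that is linear in $v_1$ also occurs, so $g$ has order $2q-3$ at the origin.

\subsection{Discrepancies}

Let $X$ be normal and $\bQ$-Gorenstein. For a prime divisor $E$ on a normal birational model of $X$, write $a(E,X)$ for its discrepancy. Then $X$ is \emph{terminal} if $a(E,X)>0$ for every exceptional $E$. No resolution of singularities is involved. We need two standard facts.

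First, let $(T,\n)$ be the local ring of a closed point of affine space, and let $h_1,h_2\in\n$ be a regular sequence such that $U=\Spec T/(h_1,h_2)$ is normal. Let $z,\gamma\in T$ and $t\in\bQ_{>0}$, and suppose that
\begin{equation}\label{eq.fedder}
(h_1h_2z)^{p^e-1}\gamma^{\lceil t(p^e-1)\rceil}\notin\n^{[p^e]}\qquad\text{for }e\gg0 .
\end{equation}
By Fedder's criterion, $(U,\Div z+t\Div\gamma)$ is sharply $F$-pure \cite{Fed83,Sch08}. It is therefore log canonical \cite[Theorem 3.3]{HW02}. Thus every divisor $E$ over $U$ satisfies
\begin{equation}\label{eq.lc}
a(E,U)+1\ge\ord_E(z)+t\ord_E(\gamma).
\end{equation}

Second, let $U\to X$ be a finite Galois cover of normal $\bQ$-Gorenstein schemes that is \'etale in codimension one. Let $E$ be a divisor over $U$ lying above a divisor $E'$ over $X$, with ramification index $e_E$ and different exponent $\delta_E$. The ramification formula gives
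\begin{equation}\label{eq.hurwitz}
a(E,U)=e_E\,a(E',X)+\delta_E .
\end{equation}
If $x$ is an integral element generating the field extension, with minimal polynomial $\chi$, then $\delta_E\le\ord_E\chi'(x)$ \cite[Chapter III, \S6]{Ser79}. Neither statement requires the residue field extension to be separable.

\section{The construction}\label{sec.construction}

We define a polynomial ring $Q$, then the reducible ring $Z$, and finally a complete intersection $A$ whose invariants give $R$. Fix an integer $r\ge1$ and put $\varepsilon=s^r$. Any $r\ge2$ will give a counterexample. A bar over a ring denotes reduction modulo $s$.

\subsection{The group and the ring $Q$}

Let $\Lambda=k[y_i\mid i\in\bZ/p]/(\sum_i y_i)$. Define $n$, $\theta$ and $\varphi_i$ by
\[
\begin{array}{llll}
n=p^2-1,\quad&\theta=y_0y_1\cdots y_{p-1},\quad&\varphi_i=\theta y_i\quad&\text{if $p$ is odd},\\[2pt]
n=1,&\theta=y_0,&\varphi_i=y_0&\text{if }p=2 .
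\end{array}
\]
Let $G=\langle\sigma\rangle$ and $H=\langle\tau\rangle$ have order $p$, and identify $P=G\times H$ with the additive group $\bF_q$. Let $\mu\subseteq k^\times$ be the group of $n$-th roots of unity, and set $\Gamma=P\times\mu$.

Put $Q=\Lambda[s,\beta]$. The group $\Gamma$ acts on $Q[\ell,u]$ as follows, where unlisted variables are fixed:
\[
\begin{array}{rl}
\sigma:&y_i\mapsto y_{i+1},\qquad \beta\mapsto\beta+\varepsilon+\varphi_0;\\[2pt]
\tau:&u\mapsto u+\ell;\\[2pt]
\zeta\in\mu:&y_i\mapsto\zeta^{1-p}y_i,\qquad \ell\mapsto\zeta\ell,\qquad u\mapsto\zeta u .
\end{array}
\]
We have $\sigma^p=1$ because $\sum_i\varphi_i=0$. The element $\theta$ is $P$-invariant and has $\mu$-weight $p-1$. The $\varphi_i$ are $\mu$-invariant, so the three actions commute. Set
\[
C=Q^\mu=\Lambda^\mu[s,\beta],\qquad I=(\theta Q)^\mu,\qquad \Delta=(\Lambda/\theta\Lambda)^\mu,\qquad B=k[s,\beta].
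\]
For odd $p$, the rings $\Lambda^\mu$ and $\Delta$ are $(p+1)$-st Veronese subrings. For $p=2$ we have $\Delta=k$. In either case $\Delta$ is Cohen--Macaulay of dimension $p-2$. Since $\varphi_0\in I$, there is a $G$-equivariant identification
\begin{equation}\label{eq.CmodI}
C/I=B\otimes_k\Delta,\qquad\text{where $\sigma$ acts on $B$ by }\beta\mapsto\beta+\varepsilon .
\end{equation}

\subsection{The ring $Z$}

Define
\[
\widetilde Z=Q[\ell,u]/(\ell^{p-1}-\theta,\ u^p-\ell^{p-1}u),\qquad Z=\widetilde Z^{\mu}.
\]
The scheme $\Spec Z$ consists of $p$ copies of $\Spec C$ glued along $V(I)$.

\begin{lemma}\label{lem.Z}
We have $Z=\{(f_c)\in C^{\bF_p}\mid f_c\equiv f_{c'}\bmod I\text{ for all }c,c'\}$. Here $\sigma$ acts on each component, and $\tau$ permutes the components cyclically.
\end{lemma}

\begin{proof}
Let $\Pi=k[\ell,u]/(u^p-\ell^{p-1}u)$. The substitutions $u=c\ell$, for $c\in\bF_p$, embed $\Pi$ in $k[\ell]^{\bF_p}$. By interpolation, this embedding is bijective in degrees $\ge p-1$. Put $x=\ell^{p-1}$. The $(p-1)$-st Veronese subring of $\Pi$ is then the ring of tuples in $k[x]^{\bF_p}$ whose entries agree modulo $x$.

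Now $\widetilde Z=Q\otimes_{k[x]}\Pi$, where $x\mapsto\theta$, and $Q$ is flat over $k[x]$. The subgroup of $\mu$ of order $p-1$ acts trivially on $Q$. Its invariants in $\widetilde Z$ are therefore the tuples in $Q^{\bF_p}$ whose entries agree modulo $\theta$. The substitutions commute with $\sigma$ and $\mu$, so taking $\mu$-invariants finishes the proof.
\end{proof}

\subsection{The rings $A$ and $R$}

Fix an integer $M>q(n+2)(\lambda+2)$. For each triple
\[
(j,b,\eta)\in\{0,1,2\}\times\{1,\dots,M\}\times\mu
\]
take a copy of $O_q^{\otimes(q-1)}$, called a \emph{block}, with its elements $\psi_{j,b,\eta}$ and $g_{j,b,\eta}$. Let $V$ be the tensor product of all the blocks, and let $\mathfrak v\subseteq V$ be the ideal generated by the variables. The group $P=\bF_q$ acts diagonally on $V$. An element $\zeta\in\mu$ carries the block $(j,b,\eta)$ identically to the block $(j,b,\zeta\eta)$.

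In $Q[\ell,u]\otimes_kV$, put
\[
h_1=\ell^{p-1}-\theta-\sum_{b,\eta}\eta^{1-p}\psi_{1,b,\eta},\qquad
h_2=u^p-\ell^{p-1}u-\sum_{b,\eta}\eta^{-p}\psi_{2,b,\eta}.
\]
Both are $P$-invariant, and their $\mu$-weights are $p-1$ and $p$. Hence $\Gamma$ acts on
\[
A=(Q[\ell,u]\otimes_kV)/(h_1,h_2).
\]
The origin, where all variables vanish, is fixed by $\Gamma$. Let $\m$ be its ideal in $A^\Gamma$, and define
\[
R=(A^\Gamma)_\m,\qquad S=(\ol A^{\,\Gamma})_\m .
\]
The ring $S$ does not depend on $r$. We will show that $S=R/sR$.

The blocks with $j=0$ do not occur in $h_1$ or $h_2$. For $1\le b\le M$, let $t_b$ be the first variable of the block $(0,b,1)$.

\subsection{The singularities of $A$}

Let $U$ be the spectrum of the local ring at the origin of either $A$ or $\ol A$.

\begin{lemma}\label{lem.U}
The scheme $U$ is a factorial complete intersection, and $\Gamma$ acts on it freely in codimension one. At each singular point of $U$ there is a $j\in\{1,2\}$ such that all the $g_{j,b,\eta}$ vanish.
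\end{lemma}

\begin{proof}
The equation $h_1$ is monic in $\ell$ and does not involve $u$, and $h_2$ is monic in $u$. So they form a regular sequence, and $A$ is finite free over $Q\otimes V$. The same holds modulo $s$.

Where some $g_{1,b,\eta}$ and some $g_{2,b',\eta'}$ are nonzero, the Jacobian matrix has rank two. This proves the last assertion. The $g_{j,b,\eta}$ involve disjoint sets of variables, so the singular locus has codimension at least $M\ge4$. A local complete intersection that is regular in codimension three is factorial \cite[Expos\'e XI, Corollaire 3.14]{SGA2}.

A nontrivial subgroup of $\Gamma$ meets $P$ or $\mu$ nontrivially. For $0\ne c\in P$ we have
\begin{equation}\label{eq.move}
t_b-c\cdot t_b=\frac{c\,t_b^2}{1+ct_b},
\end{equation}
so all the $t_b$ vanish on the fixed locus of $c$. For $1\ne\zeta\in\mu$, the $M$ independent linear forms $t_b-\zeta(t_b)$ vanish on the fixed locus of $\zeta$. All these loci have codimension at least $M$.
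\end{proof}

\begin{lemma}\label{lem.Fpure}
The scheme $U$ is $F$-pure. Let $z_1,\dots,z_M$ be independent linear forms in the variables of the blocks with $j=0$, and put $\gamma=\prod_{b=p}^Mg_{1,b,1}\,g_{2,b,1}$. Then every divisor $E$ over $U$ satisfies
\[
a(E,U)+1\ \ge\ \sum_{b=1}^M\ord_E(z_b)+\frac1{2q}\ord_E(\gamma).
\]
\end{lemma}

\begin{proof}
We verify \eqref{eq.fedder} with $z=z_1\cdots z_M$ and $t=1/2q$, working with power series at the origin. Let $h'_j$ be obtained from $h_j$ by setting the variables of the blocks with $b\ge p$ equal to zero. We claim that
\[
(h'_1h'_2)^{p-1}\notin\n^{[p]}.
\]
For $p=2$, the monomial $y_0\ell u$ occurs in $h'_1h'_2$. For odd $p$, consider the product of the squares of all variables in the blocks $(j,b,1)$ with $j\in\{1,2\}$ and $b\le p-1$. To produce this monomial, the $p-1$ factors $h'_j$ must contribute one block each. By \eqref{eq.psi} its coefficient is $\pm((p-1)!)^2\ne0$, and its exponents are less than $p$. This proves the claim. By Fedder's criterion, $(h'_1h'_2)^{p^e-1}\notin\n^{[p^e]}$ for all $e$.

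Put $a=\lceil(p^e-1)/2q\rceil$. Consider the degree in the variables of the blocks with $j\in\{1,2\}$ and $b\ge p$. The part of lowest degree of $(h_1h_2z)^{p^e-1}\gamma^a$ is
\[
(h'_1h'_2)^{p^e-1}\cdot z^{p^e-1}\cdot\prod_{j=1}^2\prod_{b=p}^M\operatorname{in}(g_{j,b,1})^a ,
\]
where $\operatorname{in}$ denotes the form of lowest degree. The displayed factors involve disjoint sets of variables. For $e\gg0$ none of them lies in $\n^{[p^e]}$, since $\operatorname{in}(g)^a$ has degree $(2q-3)a<p^e$. So their product does not lie in this monomial ideal. Now apply \eqref{eq.lc}.
\end{proof}

\section{Frobenius actions on group cohomology}

In this section we compute $\cT(P,A^\mu)$ and $\cT(P,\ol A^\mu)$. Each ring of invariants that occurs below is a finite $A^\Gamma$-algebra with a single point, the origin, over $\m$.

\subsection{Cohomology of $G$}

\begin{lemma}\label{lem.free}
The $k[G]$-modules $\Delta_{>0}$ and $\Lambda^\mu/k[\varphi_0,\dots,\varphi_{p-1}]$ are free.
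\end{lemma}

\begin{proof}
Both are zero if $p=2$, so let $p$ be odd. Put
\[
\Sigma=k[Y_0,\dots,Y_{p-1}]/(Y_0\cdots Y_{p-1}),\qquad \rho=Y_0+\dots+Y_{p-1},
\]
so that $\Lambda/\theta\Lambda=\Sigma/\rho\Sigma$. The group $G$ permutes the nonzero monomials of positive degree in $\Sigma$ freely, and $\rho$ is an invariant nonzerodivisor. Hence $[\Lambda/\theta\Lambda]_i$ is free for every $i\ge2$. This proves the first assertion.

In degree $j(p+1)$, the subring $k[\varphi_0,\dots,\varphi_{p-1}]$ is $\theta^j\Lambda_j$. The quotient $\Lambda_{j(p+1)}/\theta^j\Lambda_j$ is filtered by the modules $[\Lambda/\theta\Lambda]_{j+ip}$ with $1\le i\le j$, all of which are free.
\end{proof}

\begin{lemma}\label{lem.C}
Put $N=\prod_{i\in\bZ/p}\sigma^i(\beta)$. For $j\ge1$ we have
\[
H^j(G,C)=k[s,N],\qquad H^j(G,\ol C)=k[N],
\]
with the usual Frobenius actions.
\end{lemma}

\begin{proof}
Put $x_i=\sigma^i(\beta)$, so that $x_{i+1}-x_i=\varepsilon+\varphi_i$. The elements $\varphi_0,\dots,\varphi_{p-2}$ are algebraically independent. Therefore
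\[
C'=k[\varphi_0,\dots,\varphi_{p-1}][s,\beta]=k[s,x_0,\dots,x_{p-1}]
\]
is a polynomial ring on which $G$ permutes the $x_i$. It is the direct sum of $k[s,N]$ and a free $k[G]$-module.

The filtration of $C/C'$ by degree in $\beta$ is $G$-stable. Its graded pieces are copies of $k[s]\otimes\big(\Lambda^\mu/k[\varphi_0,\dots,\varphi_{p-1}]\big)$, which are free by Lemma \ref{lem.free}. So the inclusion of rings $k[s,N]\subseteq C$ has free cokernel, and $G$ acts trivially on its source. The same argument applies modulo $s$.
\end{proof}

\subsection{Cohomology of $P$}

Put $W=k[\beta]\otimes_k\Delta$, the reduction of $C/I$ modulo $s$. Note that $G$ fixes $\beta\in W$.

\begin{proposition}\label{prop.split}
There are quasi-isomorphisms of complexes of $A^\Gamma$-modules, commuting with Frobenius,
\begin{align*}
\cT(P,A^\mu)&\longrightarrow\cT(G,C)\oplus\bigoplus_{b\ge1}\cK(G,C/I)[-b],\\
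\cT(P,\ol A^\mu)&\longrightarrow\cT(G,\ol C)\oplus\bigoplus_{b\ge1}\cK(G,W)[-b].
\end{align*}
\end{proposition}

\begin{proof}
We have $A/\mathfrak vA=\widetilde Z$. The sequence $h_1,h_2$ is regular on $Q[\ell,u]\otimes V$ and on its quotient by $\mathfrak v$. So the Koszul complex of $h_1,h_2$ on $Q[\ell,u]\otimes\mathfrak v$ is a finite resolution of $\mathfrak vA$. This resolution is $P$-equivariant, and its terms are free over $k[P]$ by Lemma \ref{lem.weak}. Thus $\mathfrak vA$ is free, and so is its direct summand $(\mathfrak vA)^\mu$. It follows that $\cT(P,A^\mu)\to\cT(P,Z)$ is a quasi-isomorphism.

Using Lemma \ref{lem.Z}, define
\begin{equation}\label{eq.split}
\cK(H,Z)\longrightarrow C\oplus\bigoplus_{b\ge1}(C/I)[-b]
\end{equation}
by $(f_c)\mapsto f_0$ in degree zero and by $(f_c)\mapsto f_0\bmod I$ in positive degrees. The target has zero differential. This is a map of complexes because $Z\to C/I$ is $H$-invariant. It is $C$-linear, and it commutes with $\sigma$ and $F$.

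The map \eqref{eq.split} is an isomorphism on $H^0$, since $Z^H$ is the diagonal copy of $C$. It is an isomorphism on higher cohomology, since the kernel $I^{\bF_p}$ of $Z\to C/I$ is free over $k[H]$. Apply $\cK(G,-)$ and divide by $Z^P=C^G$ to obtain the first assertion. The proof modulo $s$ is identical.
\end{proof}

\subsection{Frobenius on the closed fiber}

\begin{lemma}\label{lem.W}
The ring $W$ is Cohen--Macaulay of dimension $p-1$, and Frobenius is injective on $H^{p-1}_\m(W)$.
\end{lemma}

\begin{proof}
We have $H^{p-1}_\m(W)=\bigoplus_{i\ge1}\beta^{-i}H^{p-2}_{\Delta_{>0}}(\Delta)$. So it suffices to treat $\Delta$, and we may assume that $p$ is odd.

Keep $\Sigma$ and $\rho$ from the proof of Lemma \ref{lem.free}. For $\emptyset\ne J\subseteq\bZ/p$ put $\Sigma_J=\Sigma/(Y_i\mid i\in J)$. The complex
\[
0\to\Sigma\to\bigoplus_{|J|=1}\Sigma_J\to\bigoplus_{|J|=2}\Sigma_J\to\cdots\to\Sigma_{\bZ/p}=k\to0
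\]
is exact, because for each monomial it is the augmented cochain complex of a simplex. On every term, multiplication by $\rho$ from degree $i-1$ to degree $i$ is injective if $i\ne1$. Hence the complex stays exact modulo $\rho$ in all degrees divisible by $p+1$.

Take this Veronese part and replace the last map $k^p\to k$ by its kernel. We obtain an exact complex, compatible with Frobenius,
\[
0\to\Delta\to\Delta^1\to\cdots\to\Delta^{p-1}\to0 .
\]
For $j<p-1$, the term $\Delta^j$ is a product of Veronese subrings of polynomial rings in $p-1-j$ variables. The term $\Delta^{p-1}$ is contained in $k^p$. So each $\Delta^j$ has local cohomology only in degree $p-1-j$, and Frobenius is injective there. The top local cohomology of $\Delta$ is an iterated extension of these modules.
\end{proof}

\begin{lemma}\label{lem.closed}
Frobenius is injective on $H^i_\m(\cT(G,\ol C))$ and on $H^i_\m(\cK(G,W))$ for all $i$.
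\end{lemma}

\begin{proof}
Grade $\ol C$ so that $\deg\beta=\deg\varphi_0$. Then $\sigma$ preserves degrees. The graded module $H^j(G,\ol C)=k[N]$ is finite over $k[N]$, so its local cohomology at $\m$ can be computed with respect to $N$. By \eqref{eq.dimone}, each nonzero $H^i_\m(\cT(G,\ol C))$ is $H^1_{(N)}(k[N])$, on which Frobenius is injective.

For $\cK(G,W)$ and $i\le p-1$, use Lemma \ref{lem.invariants}(c) and Lemma \ref{lem.W}. For $i\ge p$ we have $H^i_\m(\cK(G,W))=H^i_\m(\cT(G,W))$. The kernel of $W\to k[\beta]$ is free by Lemma \ref{lem.free}, and $G$ acts trivially on $k[\beta]$. So by \eqref{eq.dimone} this module is $H^1_{(\beta)}(k[\beta])$, on which Frobenius is again injective.
\end{proof}

\subsection{Frobenius on the total space}

The image of $N$ in $B$ is $\beta^p-\varepsilon^{p-1}\beta$. We denote it by $N$ as well.

\begin{lemma}\label{lem.total}
There is an isomorphism compatible with Frobenius
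\[
H^{2p+1}_\m(\cK(G,C/I))\cong H^1_{(N)}\big(k[s,N]/(s^{r(p-1)})\big).
\]
\end{lemma}

\begin{proof}
By \eqref{eq.CmodI}, the ring $C/I$ is Cohen--Macaulay of dimension $p$. The kernel $B\otimes\Delta_{>0}$ of $C/I\to B$ is free over $k[G]$. By Lemma \ref{lem.invariants}(c), the left side is therefore $H^{2p+1}_\m(\cT(G,B))$.

The ring $B$ is free over $B^G=k[s,N]$ with basis $1,\beta,\dots,\beta^{p-1}$. We have $\tr(\beta^i)=0$ for $i<p-1$ and $\tr(\beta^{p-1})=-\varepsilon^{p-1}$. Hence
\[
H^{j}(G,B)=k[s,N]/(\varepsilon^{p-1})\qquad\text{for even }j>0,
\]
and $\varepsilon^{p-1}$ annihilates all higher cohomology. The $k[s]$-span $L$ of the basis is $G$-stable, so $H^j(G,B)=k[N]\otimes_kH^j(G,L)$. For $j\geq 1$ this module is finite free over $k[N]$. Now apply \eqref{eq.dimone}.
\end{proof}

\section{The main theorem}

We can now prove the three parts of Theorem \ref{thm.main}. We first identify the closed fiber.

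\begin{lemma}\label{lem.fiber}
The natural map $R/sR\to S$ is an isomorphism.
\end{lemma}

\begin{proof}
Take $P$-invariants in $0\to A^\mu\xrightarrow{s}A^\mu\to\ol A^\mu\to0$. It suffices to show that $H^1(P,A^\mu)$ has no $s$-torsion. By Proposition \ref{prop.split} and Lemma \ref{lem.C}, this module is $k[s,N]\oplus(C/I)^G$. The second summand has no $s$-torsion by \eqref{eq.CmodI}.
\end{proof}

\begin{proposition}\label{prop.terminal}
The rings $R$ and $R/sR$ are normal, $\bQ$-factorial and terminal. For both, every divisor centered in the singular locus has discrepancy greater than $\lambda$.
\end{proposition}

\begin{proof}
By Lemma \ref{lem.fiber}, the spectrum of either ring is $X=U/\Gamma$, with $U$ as in Lemma \ref{lem.U}. So $X$ is normal. The pullback to $U$ of a Weil divisor $D$ is principal, and taking the norm shows that $|\Gamma|D$ is principal. Thus $X$ is $\bQ$-factorial.

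Exceptional divisors centered at regular points have positive discrepancy. So let $E'$ be a divisor centered at a singular point of $X$. Let $E$ be a divisor over $U$ above $E'$, with center $x\in U$.

Suppose first that the inertia group of $x$ is trivial. Then $U\to X$ is \'etale at $x$, and $x$ is a singular point of $U$. By Lemma \ref{lem.U} we have $\ord_E(\gamma)\ge M-p+1$. Lemma \ref{lem.Fpure} gives
\[
a(E',X)=a(E,U)\ge\frac{M-p+1}{2q}-1>\lambda .
\]

Suppose now that the inertia group is nontrivial. Put $m=\min_b\ord_E(t_b)$ and $m'=\max(m,1)$. If $m\ge1$, apply Lemma \ref{lem.Fpure} with $z_b=t_b$. If $m=0$, then \eqref{eq.move} shows that the inertia group meets $P$ trivially, so it contains some $1\ne\zeta\in\mu$. In that case apply the lemma with $z_b=t_b-\zeta(t_b)$. Either way,
\[
a(E,U)\ge Mm'-1 .
\]

To bound the different, factor the quotient as $U\to U/P\to X$. Each $t_b$ generates the function field of $U$ over that of $U/P$. Choose $b$ with $\ord_E(t_b)=m$. By \eqref{eq.move}, the different exponent of the first map at $E$ is at most
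\[
\ord_E\prod_{0\ne c\in P}(t_b-c\cdot t_b)=2(q-1)m .
\]
The second map is Galois of degree $n$ prime to $p$, so its different exponent is at most $n-1$. Transitivity of the different gives $\delta_E\le2(q-1)m'+q(n-1)$. By \eqref{eq.hurwitz},
\[
e_E\,a(E',X)\ge(M-2q+2)m'-1-q(n-1)>M-q(n+1)>qn\lambda .
\]
Since $e_E\le|\Gamma|=qn$, we conclude that $a(E',X)>\lambda$.
\end{proof}

\begin{proposition}\label{prop.special}
The ring $R/sR$ is $F$-injective.
\end{proposition}

\begin{proof}
We have $R/sR=((\ol A^\mu)^P)_\m$. The ring $\ol A^\mu$ is a direct summand of its finite extension $\ol A$. So it is Cohen--Macaulay, and by Lemma \ref{lem.Fpure} Frobenius is injective on its top local cohomology at the origin. By Proposition \ref{prop.split} and Lemma \ref{lem.closed}, Frobenius is injective on every $H^i_\m(\cT(P,\ol A^\mu))$. The result follows from Lemma \ref{lem.invariants}(a) and (b).
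\end{proof}

\begin{theorem}\label{thm.failure}
If $r\ge2$, then $R$ is not $F$-injective. More precisely, there is a nonzero class $\xi\in H^{2p+3}_\m(R)$ such that $F^e(\xi)=0$ if and only if $p^e\ge r(p-1)$.
\end{theorem}

\begin{proof}
We have $\dim R>M>2p+3$. So Lemma \ref{lem.invariants}(a) gives $H^{2p+3}_\m(R)\cong H^{2p+2}_\m(\cT(P,A^\mu))$. By Lemma \ref{lem.total}, the summand with $b=1$ in Proposition \ref{prop.split} contributes the Frobenius-stable direct summand
\[
H^1_{(N)}\big(k[s,N]/(s^{r(p-1)})\big).
\]
Take $\xi=[s/N]$, which is nonzero because $r(p-1)\ge2$. Then $F^e(\xi)=[s^{p^e}/N^{p^e}]$ vanishes exactly when $p^e\ge r(p-1)$.
\end{proof}

This completes the proof of Theorem \ref{thm.main}.

\section{Corollaries, and the case of index one}\label{sec.corollaries}

Normal $F$-injective rings that are not $F$-full were constructed in \cite{DSPS25}. Local cohomology modules without $F$-stable secondary representations were found in \cite{SS26}. Applying the criteria (ii) and (iii) of the introduction to Theorem \ref{thm.main}, we see that both occur for terminal singularities.

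\begin{corollary}
The $\bQ$-factorial terminal ring $S$ is $F$-injective but not $F$-full. For $r\ge2$, some local cohomology module of $R$ has no $F$-stable secondary representation.
\end{corollary}

Since $S$ does not depend on $r$, Theorem \ref{thm.failure} also shows that the closed fiber gives no bound on the order of nilpotence of Frobenius.

\begin{corollary}
For every $e\ge1$, the fixed ring $S$ has a $\bQ$-factorial terminal deformation $R$ with a class in $H^{2p+3}_\m(R)$ that is killed by some power of $F$ but not by $F^e$.
\end{corollary}

The failure of $\m$-adic stability, in the sense of \cite{DSS24}, was deduced in \cite{SS26} from their example. It too persists for terminal singularities.

\begin{corollary}
There are a $\bQ$-factorial terminal local ring $(R',\m')$ over $k$ and nonzero elements $f,x\in\m'$ such that $R'/fR'$ is $F$-injective, while $R'/(f-x^r)R'$ is not $F$-injective for any $r\ge2$.
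\end{corollary}

\begin{proof}
Let $R_r$ be the ring constructed with $\varepsilon=s^r$. Take $R'=R_1[x]_{(\m,x)}$ and $f=s$. The proof of Proposition \ref{prop.terminal} is unaffected by the extra invariant variable. The ring $R'/fR'=S[x]_{(\m,x)}$ is $F$-injective. Invariants commute with the flat base change $k[s]\to k[x]$ given by $s\mapsto x^r$, so $R'/(f-x^r)R'\cong R_r$.
\end{proof}

We now show that no example exists when the canonical class is trivial. The first step uses the twisted Frobenius action $f^{p-1}F$, as in \cite{Fed83} and in the appendix of Schwede and Singh to \cite{HMS14}.

\begin{proof}[Proof of Theorem \ref{thm.qG}]
The ring $R$ is catenary, equidimensional and $(S_2)$. The ring $R/fR$ is reduced, being $F$-injective \cite{DM24}. We claim that it is $(S_2)$.

Localize at a prime $\p\ni f$ of height at least three. Then $H^1_\p(R)=0$. Moreover $H^2_\p(R)$ has finite length, by local duality and the $(S_2)$ condition. So the connecting map $H^1_\p(R/fR)\to H^2_\p(R)$ is injective, and it carries $F^e$ to $f^{p^e-1}F^e$, which is zero for $e\gg0$. Since Frobenius is injective on $H^1_\p(R/fR)$, that module vanishes. This proves the claim.

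It follows that at each point of $\Spec R/fR$ of codimension at most two, $R$ is Cohen--Macaulay and hence Gorenstein. The natural map $R/fR\cong\omega_R/f\omega_R\to\omega_{R/fR}$ is an isomorphism at these points. Both modules are $(S_2)$, so it is an isomorphism everywhere.

An $F$-injective ring with trivial canonical module is $F$-pure \cite[Lemma 3.3]{Fed83}. Thus $R/fR$ is $F$-pure, and so $F$-split. By \cite[Corollary 4.13]{HMS14}, the ring $R$ is $F$-injective, and hence also $F$-pure.
\end{proof}

\section{A quotient singularity in characteristic two}\label{sec.klein}

We finish by proving Theorem \ref{thm.klein}. Let $p=2$, so that $P=\bF_4$, and keep $M>12(\lambda+2)$. Let $O_2=k[v,(1+v)^{-1}]$ and $y=v^2/(1+v)$. Let $P$ act on $Z'=O_2[s,\beta]$ by
\[
\tau:\ v\mapsto\frac v{1+v},\qquad\qquad\sigma:\ \beta\mapsto\beta+s^2+y .
\]
Then $P$ acts diagonally on the regular ring $A'=Z'\otimes O_4^{\otimes M}$, whose new variables we call $t_1,\dots,t_M$. In this section $(R,\m)$ is the local ring of $A'^P$ at the origin.

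\subsection{The cohomology}

We have $O_2=k[y]\oplus k[y]v$ and $O_2^H=k[y]$. So $Z'^H=k[s,\beta,y]$ is the ring $C$ of Section \ref{sec.construction} for $r=2$, and $Z'/vZ'=B$. By Lemma \ref{lem.weak}, $\cT(P,A')$ is quasi-isomorphic to $\cT(P,Z')$, and $vZ'$ is free over $k[H]$. The inclusion $C\subseteq\cK(H,Z')$ therefore gives an exact triangle
\begin{equation}\label{eq.triangle}
\cT(G,C)\longrightarrow\cT(P,Z')\longrightarrow\bigoplus_{b\ge1}\cK(G,B)[-b]\xrightarrow{\ +1\ }
\end{equation}
whose long exact sequences are compatible with Frobenius. The same holds modulo $s$.

In both cases the first map is injective on cohomology. Indeed, its composite with restriction from $P$ to $G$ is induced by the $G$-equivariantly split inclusion $C\subseteq C\oplus Cv=Z'$.

\subsection{The closed fiber}

By \eqref{eq.triangle} and Lemma \ref{lem.C}, the module $H^1(P,A')$ is an extension of $B^G$ by $k[s,N]$. It has no $s$-torsion, so $R/sR=((\ol{A'})^P)_\m$.

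Modulo $s$, the group $P$ acts freely away from the line $v=t_1=\dots=t_M=0$, on which $N$ restricts to $\beta^2$. For $j\ge1$, the triangle gives exact sequences of finite free $k[N]$-modules
\[
0\to k[N]\to H^j(P,\ol{A'})\to k[\beta]^{\oplus j}\to0 .
\]
They remain exact after applying $H^1_{(N)}$, and Frobenius is then injective on the outer terms. By \eqref{eq.dimone} and Lemma \ref{lem.invariants}, the ring $R/sR$ is $F$-injective.

\subsection{The total space}

Localize $R$ at the prime $\p$ defining the image of that line. Put $K=k(N)\subseteq R_\p$ and $D=K[s]_{(s)}$. For $j\ge2$, the triangle \eqref{eq.triangle} gives an exact sequence
\[
H^1_{(s)}(D)\xrightarrow{\ \iota\ }H^j_\p(\cT(P,Z'))\longrightarrow\bigoplus_{b\ge1}H^{j-b}_\p(\cK(G,B))\xrightarrow{\ \partial\ }H^1_{(s)}(D).
\]
When $j-b$ is positive and even, the $b$-th summand is $D/s^2D$, by Lemma \ref{lem.invariants}(c) and the proof of Lemma \ref{lem.total}. Its socle is killed by both $s$ and $F$.

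Take $j=13$. These socles span a $K$-vector space of dimension six. The kernel of $s$ on $H^1_{(s)}(D)$ has dimension one, so $\partial$ vanishes on a subspace of dimension five. The image of $\iota$ is $s$-divisible. Hence this subspace lifts to a five-dimensional subspace $L\subseteq H^{13}_\p(\cT(P,Z'))$ with $sL=0$.

Now $F(L)$ lies in the image of $\iota$ and is killed by $s^2$. So it lies in a space of dimension at most two over $K$, and hence at most four over $k(N^2)$. Frobenius is semilinear with respect to the isomorphism $K\to k(N^2)$, so it cannot be injective on $L$. Since $\dim R_\p=M+2>14$, Lemma \ref{lem.invariants}(a) shows that $R_\p$ is not $F$-injective. Therefore neither is $R$.

\subsection{The singularities}

The local rings of $A'$ and $\ol{A'}$ are regular, and $\Div(t_1\cdots t_M)$ has simple normal crossings. So $a(E,U)+1\ge\sum_b\ord_E(t_b)$ for either local scheme $U$. All the $t_b$ vanish wherever the inertia group is nontrivial. The proof of Proposition \ref{prop.terminal} now applies with $n=1$ and gives Theorem \ref{thm.main}(a).

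Finally, the forms $dv/v^2$ and $dt_b/t_b^2$ are invariant, and so are the functions $t_b^4/(1-t_b^3)$. Hence
\[
\prod_{b=1}^M\frac{t_b^4}{1-t_b^3}\cdot\Big(ds\wedge d\beta\wedge\frac{y\,dv}{v^2}\wedge\bigwedge_{b=1}^M\frac{dt_b}{t_b^2}\Big)^{\otimes2}
\]
is an invariant generator of $\omega_{A'}^{\otimes2}$. The quotient map is \'etale in codimension one, so $2K_R$ is Cartier. By Theorem \ref{thm.qG}, $K_R$ is not Cartier. This proves Theorem \ref{thm.klein}. \qed

\end{document}
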